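# Segre chains and a convergent normal form for holomorphically nondegenerate submanifolds of finite type

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

The normal form of Chern and Moser [CM] for Levi nondegenerate hypersurfaces has three properties that one would like to keep at degenerate points. It is defined by linear conditions on the defining equation, the transformation to normal form is unique up to the stability group of a model, and this transformation converges when the hypersurface is real-analytic. Ebenfelt [E, Theorem 1.1.28] constructed a normal form at the simplest degenerate points, the generic Levi degeneracies. His transformation is formal and is unique up to finitely many parameters.

Convergence has since been obtained for several classes. Kossovskiy and Zaitsev [KZ1] found a different, convergent, normal form at generic Levi degeneracies. In $\mathbb C^2$, Kolář's normal form [K1] covers all hypersurfaces of finite type but can diverge [K2]. A convergent one is given in [KZ2] when the hypersurface contains a transverse curve of constant type. Everywhere 2-nondegenerate hypersurfaces in $\mathbb C^3$ are treated in [KK], and a formal theory for weighted homogeneous hypersurface models is developed in [KMZ].

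In higher codimension, Beloshapka [B] constructed formal normal forms for perturbations of nondegenerate quadrics. Lamel and Stolovitch [LS] proved convergence of such a form under an additional condition on its coefficients. Convergence is also known in some low dimensions [ES], [S1], [S2], and for moving frame normal forms given by a well-posed cross-section [OSV]. See [KKZ] for a survey.

We prove that **a convergent normal form exists at every point of finite type of every holomorphically nondegenerate real-analytic generic submanifold, in any dimension and codimension** (Theorem 1.1.6). Each such germ $M_0$ serves as a model for all germs with the same jet of a suitable order. The normal form is given by linear conditions on the complex defining equation and, if the order is large, the normalizing transformations are parametrized exactly by the stability group of $M_0$. Neither hypothesis can be omitted (Remark 1.1.8).

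When $M_0$ is weighted homogeneous, a single normal form covers all perturbations of higher weight (Theorem 1.2.4). This includes all hypersurfaces of finite type in $\mathbb C^2$ and all Levi nondegenerate submanifolds of any codimension, without the additional conditions of [KZ2] and [LS]. For hypersurfaces, the linear conditions can also be imposed on a real defining function (Theorem 1.3.2). The real-analytic germs are then classified by a linear space of convergent series modulo a finite dimensional group.

The difficulty is that the unknown transformation must be evaluated on the unknown normal form, which ordinarily loses derivatives. We avoid this by measuring power series on a finite family of polydiscs that the Segre correspondence carries strictly into its own interior. In these norms the linearized equation also has a left inverse with no loss of derivatives.

Several ingredients come from earlier work. The reduction to a linear operator is that of [CM], and orthogonal complements for the Fischer product are used in [E] and [LS]. The iteration of reflection identities along Segre chains is due to Baouendi, Ebenfelt and Rothschild [BER1], [BER2]. Fixed point arguments in rescaled algebras of power series are standard; compare [HM]. Our theorem implies convergence and finite jet determination of formal equivalences. Those consequences are known [BMR], [Su], [JL], and we do not use them.

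The results are stated in §1. In §§2–3 we study the linearized equation along Segre chains, in §4 we construct the norms and the left inverse, and in §5 we solve the nonlinear equation. The proofs of the statements in §1 are completed in §§6–9.

## 1. Normal forms for generic submanifolds of finite type

### 1.1. The general case

We use coordinates $Z=(z,w)\in\mathbb C^n\times\mathbb C^d$, with $n,d\ge1$, and write a generic submanifold of codimension $d$ through $0$ in complex form,

$$\bar w=\Theta(Z,\bar z).\tag{1.1.1}$$

Here $\Theta(Z,\chi)$ is a $d$-vector of power series without constant terms that satisfies the reality condition

$$\bar\Theta(\chi,\Theta(Z,\chi),z)=w.\tag{1.1.2}$$

A bar on a series conjugates its coefficients. The series may be formal, and a smooth submanifold is represented by its Taylor series.

A submanifold is of *finite type* at $0$ if its CR vector fields, their conjugates and all their commutators span the complexified tangent space there. A real-analytic submanifold is *holomorphically nondegenerate* if no nonzero germ of a holomorphic vector field is tangent to it. It is *$r$-nondegenerate* at $0$ if the vectors $\partial_Z\partial_\chi^\alpha\Theta^l(0)$, $|\alpha|\le r$, $1\le l\le d$, span $\mathbb C^{n+d}$ and $r$ is minimal. This implies holomorphic nondegeneracy. We write $\operatorname{Aut}(M,0)$ for the group of germs of biholomorphisms that fix $0$ and preserve $M$.

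Assign positive integer weights $\mu_1,\dots,\mu_{n+d}$ to the components of $Z$, give $\chi$ the weights of $z$, and put $\mu=\max\mu_j$. The dilation $\delta_t$ multiplies a variable of weight $\mu_j$ by $t^{\mu_j}$. For $m\ge0$ we introduce two spaces:

- $\mathcal X_m$ consists of the $(n+d)$-vectors of polynomials in $Z$ whose $j$th component is homogeneous of weight $m+\mu_j$.
- $\mathcal F_m$ consists of the $d$-vectors of polynomials in $(Z,\chi)$ whose $l$th component is homogeneous of weight $m+\mu_{n+l}$.

Their elements have *degree* $m$. We write $\mathcal X_{\ge m}$ and $\mathcal F_{\ge m}$ for formal sums of terms of degree at least $m$. The lowest degree in a series is its *order*, denoted by ord.

The invertible maps in $\mathcal X_{\ge0}$ form a group $\mathcal G$. For $m\ge1$, the set $\mathcal G_m=\mathrm{id}+\mathcal X_{\ge m}$ is a normal subgroup, and $\mathcal G/\mathcal G_m$ is a finite dimensional algebraic group.

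Let $M_0$ be real-analytic and of finite type at $0$. By a theorem of Bloom and Graham ([BG]; see [BER1, Chapter IV]), there are holomorphic coordinates and weights in which its defining series satisfies

$$\Theta_0\in\theta+\mathcal F_{\ge1},\qquad \theta\in\mathcal F_0,\qquad \{\bar w=\theta(Z,\bar z)\}\ \text{is of finite type at }0,\tag{1.1.3}$$

and every component of $z$ has weight one. We call such coordinates *standard*. The weights of $w$ are then the Hörmander numbers of $M_0$.

For $k\ge1$, let $\mathcal C_k$ be the class of formal submanifolds (1.1.1) with $\Theta-\Theta_0\in\mathcal F_{\ge k}$. Let $\mathcal P_k$ be the group of those $P\in\mathcal G$ that map $\mathcal C_k$ onto itself. The following is proved in §6.

**Proposition 1.1.4.** *In standard coordinates, every invertible formal map that sends one member of $\mathcal C_k$ to another belongs to $\mathcal P_k$.*

Given a subspace $\mathcal N\subset\mathcal F_{\ge k}$, we say that an invertible formal map $K$ *normalizes* $M$ if $K^{-1}(M)$ is given by

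$$\bar w=\Theta_0(Z,\bar z)+N(Z,\bar z),\qquad N\in\mathcal N.\tag{1.1.5}$$

**Theorem 1.1.6.** *Let $M_0\subset\mathbb C^{n+d}$ be a real-analytic generic submanifold, holomorphically nondegenerate and of finite type at $0$, in standard coordinates. There is an integer $c\ge0$ with the following property. Put $\ell=3c+1$. For each $k>4c$ there is a real linear subspace $\mathcal N\subset\mathcal F_{\ge k}$, defined by linear equations each involving finitely many Taylor coefficients, such that:*

(a) *For every $M\in\mathcal C_k$ and every $P\in\mathcal P_k$, exactly one $K\in P\mathcal G_\ell$ normalizes $M$. Every map that normalizes $M$ arises in this way.*

(b) *If $M$ is real-analytic, then $K$ and the normal form $N$ converge.*

(c) *If $k$ is sufficiently large, every coset $P\mathcal G_\ell$ with $P\in\mathcal P_k$ contains exactly one element of $\operatorname{Aut}(M_0,0)$.*

*The same $c$ works when $M_0$ is replaced by any real-analytic member of $\mathcal C_{c+1}$. If $M_0$ is $r$-nondegenerate, one can take $c=(4(d+1)r+1)\mu$.*

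The freedom in (c) cannot be reduced, since every element of $\operatorname{Aut}(M_0,0)$ normalizes $M_0$.

By the last two assertions, (a) and (b) can always be applied with a polynomial model, obtained by truncating the real defining equations. They also give a formal normal form for every *smooth* finitely nondegenerate submanifold of finite type, and in particular for every smooth finitely nondegenerate hypersurface.

Parts (a) and (b) immediately yield the following.

**Corollary 1.1.7.** *Two real-analytic members of $\mathcal C_k$, $k>4c$, are biholomorphically equivalent at $0$ if and only if they have a normal form in common.*

**Remark 1.1.8.** Both hypotheses on $M_0$ are needed.

(i) Suppose that a holomorphic vector field $Y\not\equiv0$ is tangent to $M_0$. The flows of $\varphi Y$, with $\varphi$ holomorphic and vanishing to high order, are automorphisms of $M_0$ tangent to the identity to arbitrarily high order. Uniqueness therefore fails for $M=M_0$.

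(ii) For all $n,d$ there are holomorphically nondegenerate real-analytic germs $M_0$ and $M$ that are formally but not biholomorphically equivalent [KS, Theorem C]. After a polynomial change of coordinates in $M$, the formal equivalence is tangent to the identity to any prescribed order. It normalizes $M$, with $N=0$, and it diverges. Thus (a) and (b) cannot both hold in general without finite type.

### 1.2. The homogeneous case

For $X=(f,g)\in\mathcal X_{\ge1}$, split like $(z,w)$, the linearized action on the defining equation is the real linear operator

$$LX=\Theta_{0,Z}(Z,\chi)\,X(Z)+\Theta_{0,\chi}(Z,\chi)\,\bar f(\chi,\Theta_0)-\bar g(\chi,\Theta_0).\tag{1.2.1}$$

Now allow arbitrary weights, and suppose that $\Theta_0=\theta\in\mathcal F_0$. Then $L\mathcal X_m\subset\mathcal F_m$.

Consider finitely many polydiscs in $\mathbb C^{n+d}\times\mathbb C^n$, not necessarily centered at $0$. Let $T_j$ be their distinguished boundaries and $\lambda_j$ the invariant probability measures on these tori. They define a real inner product on vectors of polynomials,

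$$\langle G,H\rangle=\operatorname{Re}\sum_j\int_{T_j}G(Z,\chi)\cdot\overline{H(Z,\chi)}\;d\lambda_j .\tag{1.2.2}$$

Denoting components of degree $m$ by a subscript, put

$$\begin{aligned}
\mathcal N&=\{N\in\mathcal F_{\ge1}: N_m\perp L\mathcal X_m\ \text{for all }m\},\\
\mathcal X'&=\{X\in\mathcal X_{\ge1}: X_m\perp\ker L|_{\mathcal X_m}\ \text{for all }m\}.
\end{aligned}\tag{1.2.3}$$

**Theorem 1.2.4.** *Let $M_0$ be weighted homogeneous, holomorphically nondegenerate and of finite type at $0$. The polydiscs can be chosen so that the following holds. For every $M\in\mathcal C_1$ and every $P\in\operatorname{Aut}(M_0,0)\cap\mathcal G$, there is exactly one $X\in\mathcal X'$ such that $K=P\circ(\mathrm{id}+X)$ normalizes $M$. Every $K\in\mathcal G$ that normalizes $M$ is obtained in this way from a unique $P$. If $M$ is real-analytic, then $K$ and the normal form converge.*

**Corollary 1.2.5.** *Each of the following classes has a convergent normal form whose normalizing transformations are parametrized by the stability group of the model:*

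(i) *the hypersurfaces of finite type in $\mathbb C^2$ with a given model $\operatorname{Im}w=p(z,\bar z)$, where $p\ne0$ is homogeneous and has no harmonic terms;*

(ii) *the submanifolds with a given tangent quadric $\operatorname{Im}w=Q(z,\bar z)$, where the $d$ Hermitian forms in $Q$ are linearly independent and have no common kernel;*

(iii) *the hypersurfaces with a generic Levi degeneracy and a given Levi signature.*

In (i) and (ii) the coordinates are standard, so every formal equivalence lies in $\mathcal G$ by Proposition 1.1.4.

Case (iii) is the class of [E], for which the conclusion is due to [KZ1]. As in [KZ1], give $z'=(z_1,\dots,z_{n-1})$, $z_n$ and $w$ the weights $3$, $2$ and $6$. The equation [E, (1.1.4)] is then a perturbation of higher weight of the 2-nondegenerate model

$$\operatorname{Im}w=\sum_{j<n}\pm|z_j|^2+2\operatorname{Re}(z_n^2\bar z_n).$$

A formal equivalence preserves the Levi kernel, which is the $z_n$-axis, so its $z'$-components have weight at least $3$. It also preserves the Segre variety of $0$, on which $w$ has weight greater than $6$, so its $w$-component has weight at least $6$. It therefore lies in $\mathcal G$.

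### 1.3. Real equations for hypersurfaces

The series in (1.1.5) are subject to the reality condition (1.1.2). For hypersurfaces this constraint can be removed.

Let $d=1$, and let $\rho_0(Z,\bar Z)$ be a real-analytic real defining function of $M_0$, homogeneous in the situation of §1.2. Let $\mathcal H_m$ be the space of real polynomials in $(Z,\bar Z)$ that are homogeneous of weight $m+\mu_{n+1}$. In place of (1.1.5), consider equations

$$\rho_0(Z,\bar Z)+N(Z,\bar Z)=0,\qquad N\in\mathcal N^{\mathbb R}.\tag{1.3.1}$$

**Theorem 1.3.2.** *For $d=1$, Theorems 1.1.6 and 1.2.4 also hold with (1.3.1) in place of (1.1.5), for a suitable linear subspace $\mathcal N^{\mathbb R}$ of $\mathcal H_{\ge k}$ or $\mathcal H_{\ge1}$, respectively. The series $N$ is uniquely determined by $M$ and $K$.*

Every element of $\mathcal N^{\mathbb R}$ defines a hypersurface. Since $\mathcal G_\ell$ is normal, renormalizing a normal form by Theorem 1.1.6(a) defines a group action. We obtain the following description of the moduli space.

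**Corollary 1.3.3.** *For $d=1$ and $k>4c$, the biholomorphic equivalence classes of real-analytic members of $\mathcal C_k$ are the orbits of a finite dimensional Lie group acting on the vector space of convergent series in $\mathcal N^{\mathbb R}$. For large $k$, this group is $\operatorname{Aut}(M_0,0)$.*

The series $N$ in (1.3.1) may depend on both $\operatorname{Re}w$ and $\operatorname{Im}w$. We do not obtain linear conditions on a real graph $\operatorname{Im}w=\Phi(z,\bar z,\operatorname{Re}w)$, and we do not decide whether the particular normal form of [E] converges. Complex defining equations are also used in [KZ2, Theorem 2].

## 2. Segre chains

In §§2–5 the weights are arbitrary. We assume that $\Theta_0$ converges and satisfies (1.1.3), and that $M_0$ is holomorphically nondegenerate. The leading part $\theta$ may be holomorphically degenerate.

Put
$$\sigma(Z,\chi)=\overline{(\chi,\theta(Z,\chi))}.$$
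For $p,p'\in\mathbb C^{n+d}$, write $p\sim p'$ if $p'=\sigma(p,\chi)$ for some $\chi$, necessarily $\chi=\overline{z(p')}$. Since $\theta$ satisfies (1.1.2), this relation is symmetric and $\theta_w$ is everywhere invertible.

A *chain* is a sequence $p_0\sim p_1\sim\dots\sim p_s$. Its $i$th *link* is the pair $(p_{i-1},\overline{z(p_i)})$.

For a series $h$, let $h^{[i]}$ denote $h$ if $i$ is odd and $\bar h$ if $i$ is even. Chains are parametrized by $Z=p_0$ and $x=(x^1,\dots,x^s)\in\mathbb C^{ns}$ through the polynomial maps

$$v^0=Z,\qquad v^i=\bigl(x^i,\theta^{[i]}(v^{i-1},x^i)\bigr).\tag{2.1}$$

Here $p_i=v^i$ for even $i$, and $p_i=\overline{v^i}$ for odd $i$. The $i$th link is $(v^{i-1},x^i)$ for odd $i$ and its conjugate for even $i$.

Call a chain *regular* if $\partial v^s/\partial x$ has rank $n+d$ there. A regular chain stays regular when it is prolonged, because $\theta_w$ is invertible. A chain with a regular final segment is also regular.

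We use the criterion of Baouendi, Ebenfelt and Rothschild [BER3, Theorem 1.1]: *a generic submanifold of codimension $d$ is of finite type at $0$ if and only if its iterated Segre map $x\mapsto v^{d+1}(0,x)$ has generic rank $n+d$.*

From now on, $s=4(d+1)$.

**Lemma 2.2.** *There is a bounded open set $S\ni0$ in $\mathbb C^{n+d}$ such that every $p_0\in\overline S$ is the initial point of a chain $p_0\sim\dots\sim p_s$ with the following properties: $p_s=0$, the points $p_1,\dots,p_s$ lie in $S$, and the chain $p_1\sim\dots\sim p_s$ is regular.*

*Proof.* By the criterion, there is a regular chain of length $d+1$ starting at $0$. Following it out and back gives a regular chain of length $s_0=2(d+1)$ from $0$ to $0$. By the implicit function theorem, there is a polydisc $B$ centered at $0$ such that each point of $\overline B$ is joined to $0$ by a regular chain of length $s_0$ depending continuously on the point. We call these the return chains. Let $E_i$ be the compact set of their $i$th points.

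If $\Omega$ is open, the set of points related to some point of $\Omega$ is open, being a projection of $\sigma^{-1}(\Omega)$. Put $S_{s_0}=B$. For $i=s_0-1,\dots,1$ we can then choose a bounded open set $S_i\supset E_i$ such that each point of $\overline{S_i}$ is related to a point of $S_{i+1}$. Let $S=S_1\cup\dots\cup S_{s_0}$.

From a point of $\overline{S_i}$ with $i<s_0$, we reach $B$ in $s_0-i$ steps through $S$. From a point of $\overline B$, we reach $0\in B$ in $s_0$ steps through $S$ along its return chain. In either case at least one step is taken. Append the return chain of the point reached, and then repeat the point $0$ until the length is $2s_0=s$. The resulting chain has the required properties. ∎

## 3. The linearized equation along a chain

Let $V^i(Z,x)$ be the convergent series defined by (2.1) with $\Theta_0$ in place of $\theta$. Give each $x^i$ the weights of $z$. By (1.1.3),
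$$V^i_t(Z,x)=\delta_t^{-1}V^i(\delta_tZ,\delta_tx)$$
is holomorphic for $(Z,x)$ in any given bounded set and small complex $t$, and $V^i_0=v^i$.

**Lemma 3.1.** *There are an integer $r$, a convergent series $D(Z,x)\not\equiv0$, and matrices $A_{i\alpha}$, $A_\beta$ of convergent series in $(Z,x)$ such that, for all $X\in\mathcal X_{\ge1}$ and $G=LX$,*

$$\begin{aligned}
D\cdot X(Z)={}&\sum_{|\alpha|\le r}A_{1\alpha}\,(\partial_\chi^\alpha G)(Z,x^1)
+\sum_{i=2}^s\sum_{|\alpha|\le sr}A_{i\alpha}\,(\partial^\alpha G^{[i]})(V^{i-1},x^i)\\
&+\sum_{|\beta|\le sr}A_\beta\,(\partial^\beta X)(V^s).
\end{aligned}\tag{3.2}$$

*If $M_0$ is $r$-nondegenerate, one can use this $r$ and have $D(0)\ne0$.*

It will be essential that the first sum contains no derivatives in $Z$.

*Proof.* The rows $\partial_Z\partial_\chi^\alpha\Theta_0^l(Z,0)$ have rank $n+d$ over the field of meromorphic germs. Otherwise there would be a convergent $Y(Z)\not\equiv0$ with $\Theta_{0,Z}Y\equiv0$, which is a holomorphic vector field tangent to $M_0$. Hence we can select $n+d$ rows $\partial_Z\partial_\chi^\alpha\Theta_0^l(Z,\chi)$, with $|\alpha|\le r$, whose determinant $\Delta(Z,\chi)$ is not identically zero. In the $r$-nondegenerate case we can arrange $\Delta(0)\neq0$.

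Apply the corresponding derivatives $\partial^\alpha_\chi$ to the corresponding components of (1.2.1). Cramer's rule gives

$$\Delta\cdot X(Z)=\sum_{|\alpha|\le r}a_\alpha\,\partial_\chi^\alpha G(Z,\chi)+\sum_{|\beta|\le r}b_\beta\,(\partial^\beta\bar X)(\chi,\Theta_0(Z,\chi)),\tag{3.3}$$

where the coefficients are convergent and independent of $X$.

Now differentiate (3.3) in $Z$. By induction on $|\gamma|$, the series $\Delta^{1+|\gamma|}\partial^\gamma X(Z)$ is a combination, with convergent coefficients, of the derivatives of order at most $r+|\gamma|$ of $G$ at $(Z,\chi)$ and of $\bar X$ at $(\chi,\Theta_0)$. Conjugating coefficients gives the analogous identities for $\bar X$.

Start with (3.3) at $\chi=x^1$. Use these identities to eliminate the derivatives of $\bar X$ at $V^1$, then those of $X$ at $V^2$, and so on. After $s$ steps we obtain (3.2), where $D$ is a product of powers of the series $\Delta^{[i]}(V^{i-1},x^i)$. None of these is identically zero, because $(Z,x)\mapsto(V^{i-1},x^i)$ is a submersion at $0$. ∎

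We next choose $x$ so that the end point $V^s$ is much closer to $0$ than the initial point. We write $\partial_0B$ for the distinguished boundary of a polydisc $B$.

**Lemma 3.4.** *For each $Z_*\in\overline S$ there are a polydisc $B$ centered at $Z_*$, a point $q\in S$, an integer $e\ge0$, and a map $x(t,Z)$ holomorphic near $\{0\}\times\overline B$, such that:*

(i) *$x^1(t,Z)$ is constant;*

(ii) *$V^s(\delta_tZ,\delta_tx(t,Z))=\delta_{t^2}q$;*

(iii) *$t^{-e}D(\delta_tZ,\delta_tx(t,Z))$ is holomorphic near $\{0\}\times\overline B$ and has no zeros on $\{0\}\times\partial_0B$;*

(iv) *for $Z\in\overline B$, the points $p_1,\dots,p_s$ of the chain with parameters $(Z,x(0,Z))$ lie in $S$.*

*If $D(0)\ne0$, then $e=0$.*

*Proof.* Let $(Z_*,x_*)$ be the parameters of a chain from Lemma 2.2. Split $x=(y,y')$, where $y'$ consists of $n+d$ of the coordinates of $x^2,\dots,x^s$ and $\partial v^s/\partial y'$ is invertible at $(Z_*,x_*)$. In particular, $x^1$ is part of $y$. Solve
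$$V^s_t(Z,y,y')=\delta_tq$$
for $y'$ as a holomorphic function of $(t,Z,y,q)$ near $(0,Z_*,y_*,0)$.

For fixed small $t\ne0$, the map $(Z,y,q)\mapsto(Z,x)$ is locally biholomorphic. Hence $D(\delta_tZ,\delta_tx)$ is not identically zero as a function of $(t,Z,y,q)$. Write it as $t^eD_1$ with $D_1|_{t=0}\not\equiv0$. Fix $(y,q)$ close to $(y_*,0)$ so that $h(Z)=D_1(0,Z,y,q)$ is not identically zero. This defines $x(t,Z)$, and (i) and (ii) hold. Since $S$ is open, we also have $q\in S$ and (iv), provided $(y,q)$ is close enough and $B$ is small enough.

Finally, give $B$ the radii $\eta^{a_1},\dots,\eta^{a_{n+d}}$, with rationally independent $a_j>0$. For small $\eta$, one monomial of the Taylor series of $h$ at $Z_*$ dominates the sum of the others on $\partial_0B$. This proves (iii). ∎

## 4. A left inverse for the linearized operator

Cover $\overline S$ by polydiscs $B_1,\dots,B_J$ from Lemma 3.4, with associated data $x_j,q_j,e_j$. Let $\chi_j$ be the constant $x_j^1$. By (iv), there are polydiscs $B_j'\subset\mathbb C^n$ centered at $\chi_j$ such that

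$$\sigma(\overline{B_j}\times\overline{B_j'})\subset S.\tag{4.1}$$

Let $E$ be the compact set consisting of $(0,0)$ and the links numbered $2,\dots,s$ of the chains $(Z,x_j(0,Z))$, for $Z\in\overline{B_j}$ and $j\le J$. Each $(Z,\chi)\in E$ satisfies $Z\in S$ and $\sigma(Z,\chi)\in S$. We can therefore cover $E$ by further polydiscs $B_j\times B_j'$, $J<j\le J'$, that satisfy (4.1) and $\overline{B_j}\subset S$.

Let $W$ be the union of all $J'$ polydiscs $B_j\times B_j'$. We use all of them in (1.2.2) and denote the resulting norm by $|\cdot|_T$.

**Lemma 4.2.** *The following hold for polynomials $h(Z,\chi)$, with constants independent of $h$.*

(a) *Any given derivative of $h$ is bounded by $C|h|_T$ on any given compact subset of $W$.*

(b) *For $j\le J$, the norm of $\partial_\chi^\alpha h(\cdot,\chi_j)$ in $L^2(\partial_0B_j)$ is at most $C_\alpha|h|_T$.*

(c) *On polynomials in $Z$ alone, $|\cdot|_T$ is equivalent to the norm of $\bigoplus_{j\le J}L^2(\partial_0B_j)$. There is $\varepsilon>0$ such that these polynomials satisfy*
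$$|\bar h(\chi,\theta(Z,\chi)+\eta)|\le C|h|_T\qquad\text{for }(Z,\chi)\in\overline W,\ \max_l|\eta_l|\le\varepsilon.$$

(d) *If $h$ is homogeneous of weight $m$, then $\sup_{\overline W}|h|\le(1+m)^b|h|_T$, where $b=n+d$.*

*Proof.* Parts (a) and (b) follow from Cauchy's formula. For (c), note that $\sigma(\overline W)$ and the sets $\overline{B_j}$ with $j>J$ are compact subsets of $S\subset B_1\cup\dots\cup B_J$, and apply Cauchy's formula on these $J$ polydiscs. For (d), expand $h$ about the center of a polydisc. The expansion has at most $(1+m)^{2b}$ terms, and they are orthogonal on the torus. Apply the Cauchy–Schwarz inequality. ∎

For a scalar series $h=\sum h_m$, decomposed by weight, put

$$\|h\|=2^b\sum_m(1+m)^b|h_m|_T.\tag{4.3}$$

If $i\le m$, then (d) gives
$$(1+m+i)^b|g_mh_i|_T\le2^b(1+m)^b(1+i)^b|g_m|_T|h_i|_T.$$
Hence $\|gh\|\le\|g\|\,\|h\|$, and the series of finite norm form a Banach algebra. Since $0\in W$, part (d) also shows that a series of finite norm converges. The norm of a vector is the sum of the norms of its components.

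For $X=\sum X_m$, decomposed by degree, and $t>0$, put
$$X^t=\sum t^mX_m=\delta_t^{-1}\circ X\circ\delta_t,\qquad \|X\|_t=\|X^t\|.$$
We use the same notation in $\mathcal F_{\ge0}$. Uniformly in $t$, the norm $\|X\|_t$ is equivalent to $\sum(1+m)^bt^m|X_m|_T$.

If $F\in\mathcal F_{\ge k}$ converges, then $t^{-k}F^t$ is uniformly bounded on any given polydisc for small $t$. Thus $F^t$ and its first derivatives have norm $O(t^k)$.

Call a real linear operator $\Psi$ between such spaces *tame with loss $c\in\mathbb Z$* if, for all $G$ and all small $t>0$,
$$\operatorname{ord}\Psi G\ge\operatorname{ord}G-c,\qquad \|\Psi G\|_t\le Ct^{-c}\|G\|_t.$$
Losses add under composition. If $\Psi$ has loss $-1$, the Neumann series shows that $(I-\Psi)^{-1}$ exists and has loss $0$.

An operator defined on homogeneous terms extends to a tame operator with loss $c$ provided that, for $G$ of degree $i$,

$$(\Psi G)_m=0\quad\text{if }m<i-c,\qquad |(\Psi G)_m|_T\le C\Lambda^{m-i}|G|_T,\tag{4.4}$$

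with fixed $C$ and $\Lambda$. Indeed, $(1+m)^b\le(1+i)^b(1+|m-i|)^b$, and $\sum_{\nu\ge-c}(1+|\nu|)^b(\Lambda t)^\nu=O(t^{-c})$.

**Lemma 4.5.** *Let $Y$ be a $d$-vector of series without constant terms, with $\|Y\|<\varepsilon/2$. Then*
$$\|\bar X(\chi,\theta+Y)\|\le C\|X\|,$$
*and this expression is holomorphic in $Y$. Consequently, $L$ is tame with loss $0$. If $L_1$ is the operator (1.2.1) for a convergent $\Theta_1\in\Theta_0+\mathcal F_{\ge k}$, then $L_1-L$ is tame with loss $-k$.*

*Proof.* Expand
$$\bar X(\chi,\theta+Y)=\sum_\beta\frac1{\beta!}(\partial_w^\beta\bar X)(\chi,\theta)\,Y^\beta.$$
If $h(Z)$ has weight $m$, then $(\partial_w^\beta\bar h)(\chi,\theta)/\beta!$ is homogeneous of weight at most $m$. By Lemma 4.2(c) and Cauchy's estimates, it is bounded on $\overline W$ by $C\varepsilon^{-|\beta|}|h|_T$. The coefficient of $Y^\beta$ therefore has norm at most $C\varepsilon^{-|\beta|}\|X\|$, which proves the first assertion.

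The series $(LX)^t$ is given by (1.2.1) with $\Theta_0^t$ and $X^t$. The other assertions follow, since $\|\Theta_0^t-\theta\|=O(t)$, while $\Theta_1^t-\Theta_0^t$ and its first derivatives have norm $O(t^k)$. ∎

**Theorem 4.6.** *Put $c=\max_je_j+(sr+1)\mu$ and $\ell=3c+1$. There is an operator $\pi:\mathcal F_{\ge1}\to\mathcal X_{\ge\ell}$, tame with loss $c$, such that $\pi LX=X$ for all $X\in\mathcal X_{\ge\ell}$.*

*Proof.* Fix $j\le J$. Substitute $(\delta_tZ,\delta_tx_j(t,Z))$ in (3.2), with $Z\in\partial_0B_j$. Divide by $D$, using Lemma 3.4(iii), and apply $\delta_t^{-1}$. We obtain an identity

$$\sum_mt^mX_m(Z)=\mathrm I_j(G)+\mathrm{II}_j(X)\tag{4.7}$$

of formal Laurent series in $t$ with coefficients in $L^2(\partial_0B_j)^{n+d}$. Here $\mathrm I_j$ comes from the first two sums in (3.2), and $\mathrm{II}_j$ from the last. The expression $\mathrm I_j(G)$ is defined for every $G\in\mathcal F_{\ge1}$.

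Let $G\in\mathcal F_i$. The derivatives of $G$ in (3.2) are homogeneous of weight at least $i-sr\mu$. After extracting the corresponding powers of $t$, those in the first sum are evaluated at $(Z,\chi_j)$, so Lemma 4.2(b) applies to them.

Those in the second sum are evaluated at $(V_t^{\nu-1},x_j^\nu)$, $2\le\nu\le s$. At $t=0$ these points, conjugated when $\nu$ is even, belong to $E$. They stay in a fixed compact subset of $W$ for complex $|t|\le t_0$, if $t_0<1$ is small. So Lemma 4.2(a) applies.

It follows that $t^{c-i}\,\mathrm I_j(G)$ is an $L^2$-valued holomorphic function on $|t|\le t_0$, bounded by $C|G|_T$. The constants $C$ and $t_0$ do not depend on $i$. Hence the coefficient of $t^m$ in $\mathrm I_j(G)$ vanishes for $m<i-c$ and has norm at most $C't_0^{-(m-i)}|G|_T$.

Next let $X\in\mathcal X_i$, with $i\ge\ell$. By Lemma 3.4(ii), the derivatives in $\mathrm{II}_j(X)$ are evaluated at $\delta_{t^2}q_j$, where $q_j\in S$. Homogeneity and Lemma 4.2(a) show that $t^{2c-2i}\,\mathrm{II}_j(X)$ is holomorphic and bounded by $C|X|_T$. Since $2i-2c\ge i+1$, the coefficient of $t^m$ in $\mathrm{II}_j(X)$ vanishes for $m\le i$ and has norm at most $Ct_0^{-(m-i)}|X|_T$.

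Regard $\mathcal X_m$ as a subspace of $\bigoplus_{j\le J}L^2(\partial_0B_j)^{n+d}$. For $m\ge\ell$, define $(\pi_0G)_m$ as the orthogonal projection onto $\mathcal X_m$ of the coefficient of $t^m$ in $(\mathrm I_j(G))_{j\le J}$. Define $(\Psi X)_m$ in the same way from $(\mathrm{II}_j(X))_{j\le J}$.

By Lemma 4.2(c) and (4.4), $\pi_0$ is tame with loss $c$, and $\Psi$ is tame with loss $-1$. By (4.7),
$$X=\pi_0LX+\Psi X\qquad\text{for }X\in\mathcal X_{\ge\ell}.$$
Take $\pi=(I-\Psi)^{-1}\pi_0$. ∎

## 5. The nonlinear equation

Let $M$ be defined by $\Theta=\Theta_0+F$, with $F\in\mathcal F_{\ge1}$. Let $K=\mathrm{id}+X$, with $X=(f,g)\in\mathcal X_{\ge1}$. Substituting $K$ in (1.1.1), we find that $K^{-1}(M)$ is defined by $\Theta_0+N$, where

$$\begin{aligned}
N&=\Theta\bigl(Z+X(Z),\ \chi+\bar f(\chi,\Theta_0+N)\bigr)-\bar g(\chi,\Theta_0+N)-\Theta_0\\
&=F+LX+R(X,N).
\end{aligned}\tag{5.1}$$

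The second line defines $R$, which also depends on $F$. We have $R(0,N)=0$.

By Taylor's formula, $R$ is a sum of multilinear expressions in $F,X,N$, each with at least two factors. Degrees add in these expressions, because (5.1) commutes with rescaling. Thus, if $F,X,N,\tilde X,\tilde N$ have order at least $a\ge1$, then

$$\operatorname{ord}\bigl(R(X,N)-R(\tilde X,\tilde N)\bigr)\ge a+\min\bigl(\operatorname{ord}(X-\tilde X),\operatorname{ord}(N-\tilde N)\bigr).\tag{5.2}$$

In particular, (5.1) has only one solution $N\in\mathcal F_{\ge1}$ for a given $X$. That solution describes $K^{-1}(M)$, so the reality condition holds automatically and need not be imposed.

**Lemma 5.3.** *Suppose that $F\in\mathcal F_{\ge k}$ converges. There are $C,\varrho_0>0$ such that, for small $t$ and $\varrho\le\varrho_0$, the map $R$ has Lipschitz constant at most $C(t^k+\varrho)$ on the ball $\|X\|_t+\|N\|_t\le\varrho$.*

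*Proof.* Rescale the right side of the first line of (5.1), and regard $X^t,\bar X^t,N^t$ as independent variables. By Lemma 4.5, the series $\bar X^t(\chi,\Theta_0^t+N^t)$ is a holomorphic function of these variables, uniformly bounded on a ball independent of $t$.

The series $\Theta^t$ is uniformly bounded on an arbitrarily large polydisc when $t$ is small. Substituting elements of our Banach algebra into it therefore gives a holomorphic map, again uniformly bounded on a fixed ball. By Cauchy's estimates, the rescaled right side of (5.1) has uniformly bounded second derivatives on a smaller fixed ball.

Before rescaling, its differential at the origin is $(X,N)\mapsto L_1X$, where $L_1$ is the operator (1.2.1) for $\Theta$. Thus $dR(0,0)=L_1-L$, which has norm $O(t^k)$ by Lemma 4.5. ∎

**Proposition 5.4.** *Let $a,k,c'$ be integers with $0\le2c'<k$ and $a\le k\le2a$. Let $\mathcal X'\subset\mathcal X_{\ge a}$ be a real subspace with $L\mathcal X'\subset\mathcal F_{\ge k}$. Suppose that $\pi':\mathcal F_{\ge k}\to\mathcal X'$ is tame with loss $c'$ and that $\pi'L$ is the identity on $\mathcal X'$. Then, for every $F\in\mathcal F_{\ge k}$, equation (5.1) has exactly one solution $(X,N)\in\mathcal X'\times\ker\pi'$. This solution converges if $F$ does.*

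*Proof.* For $(X,N)\in\mathcal X_{\ge a}\times\mathcal F_{\ge k}$, put $G=F+R(X,N)$. By (5.2) and $2a\ge k$, we have $G\in\mathcal F_{\ge k}$. Define
$$\Phi(X,N)=(-\pi'G,\ G-L\pi'G).$$
This map takes values in $\mathcal X'\times\ker\pi'$, and its fixed points solve (5.1). Conversely, applying $\pi'$ to (5.1) shows that every solution in $\mathcal X'\times\ker\pi'$ is a fixed point.

By (5.2), $\Phi$ raises the order of differences by at least $a-c'\ge1$. It therefore has exactly one formal fixed point.

Suppose that $F$ converges. Then $\|\Phi(0,0)\|_t\le C_1t^{k-c'}$. On the ball of radius $\varrho=2C_1t^{k-c'}$, Lemma 5.3 bounds the Lipschitz constant of $\Phi$ by
$$Ct^{-c'}(t^k+\varrho)=O(t^{k-2c'}).$$
For small $t$ this is at most $1/2$, so $\Phi$ is a contraction of the ball into itself. The formal fixed point thus has finite norm $\|\cdot\|_t$, and it converges. ∎

## 6. Proof of Proposition 1.1.4

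Let $K(M')=M$, with $M,M'\in\mathcal C_k$. We first show that $K\in\mathcal G$.

Let $u(x)$ and $u'(x)$ be the formal maps $V^s(0,x)$ constructed from $M$ and $M'$. In standard coordinates every $x^i$ has weight one. The $j$th components of $u$ and $u'$ thus equal $v^s_j(0,x)$, which is homogeneous of degree $\mu_j$, plus terms of higher degree. The map $v^s(0,\cdot)$ has generic rank $n+d$. Hence the lowest weight in a series $h(Z)$ equals the order of vanishing of $h\circ u'$.

Since $K$ maps Segre varieties to Segre varieties, $K\circ u'=u\circ\varphi$ for a formal map $\varphi$ with $\varphi(0)=0$. Its components are the $z$-components of $\bar K$ and $K$, alternately, at the successive points of the chain. Therefore $K_j\circ u'$ vanishes to order at least $\mu_j$, and $K\in\mathcal G$.

The rest of the proof is valid for arbitrary weights, given that $K\in\mathcal G$. Split $K=(K',K'')$ like $(z,w)$. The defining series of $M$ and $M'$ are related by

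$$\bar K''(\chi,\Theta')=\Theta\bigl(K(Z),\bar K'(\chi,\Theta')\bigr).\tag{6.1}$$

The Jacobian determinant of this equation with respect to $\Theta'$ at the origin is nonzero, because $M'$ is a graph. It is unchanged by rescaling, so it depends only on the terms of degree zero in $K$ and $\Theta$.

Apply the implicit function theorem to (6.1) with $K^t$ and $\Theta^t$, treating $t$ as a parameter. It shows that $(\Theta')^t$ modulo $t^k$ is determined by $K^t$ and $\Theta^t$ modulo $t^k$. Thus $K^{-1}$ maps all of $\mathcal C_k$ into $\mathcal C_k$. By symmetry so does $K$, and $K\in\mathcal P_k$. ∎

The argument also shows that $\mathcal P_{k+1}\subset\mathcal P_k$ and $\mathcal G_k\subset\mathcal P_k$. Moreover, $\mathcal P_k/\mathcal G_k$ is a real algebraic subgroup of $\mathcal G/\mathcal G_k$, defined by (6.1) modulo $\mathcal F_{\ge k}$ with $\Theta=\Theta'=\Theta_0$.

## 7. Proof of Theorem 1.1.6

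Take $c,\ell,\pi$ from Theorem 4.6, and let $k>4c$, so that $k-c\ge\ell$. Put
$$\mathcal X'=\{X\in\mathcal X_{\ge\ell}:LX\in\mathcal F_{\ge k}\}.$$
Since $X=\pi LX$ on $\mathcal X_{\ge\ell}$, we have $\mathcal X_{\ge k}\subset\mathcal X'\subset\mathcal X_{\ge k-c}$. Thus $\mathcal X'=\mathcal V\oplus\mathcal X_{\ge k}$, where $\mathcal V$ is a subspace of the finite dimensional space $\bigoplus_{k-c\le m<k}\mathcal X_m$.

Let $\Pi:\mathcal X_{\ge k-c}\to\mathcal X'$ project this finite dimensional space onto $\mathcal V$ and be the identity on $\mathcal X_{\ge k}$. By (4.4), $\Pi$ is tame with loss $c$. Define
$$\pi'=\Pi\pi|_{\mathcal F_{\ge k}},\qquad \mathcal N=\ker\pi'.$$
The equation $(\pi'N)_m=0$ involves only the terms of $N$ of degree at most $m+2c$. Proposition 5.4 applies with $a=k-c$ and $c'=2c$.

We claim that

$$\mathcal P_k\cap\mathcal G_\ell\subset\mathrm{id}+\mathcal X'\subset\mathcal G_{k-c}.\tag{7.1}$$

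Let $\mathrm{id}+X\in\mathcal P_k\cap\mathcal G_\ell$, and put $m=\operatorname{ord}X$. Equations (5.1) and (5.2), with $F=0$ and $N\in\mathcal F_{\ge k}$, give $\operatorname{ord}LX\ge\min(k,2m)$. If $2m<k$, then $X=\pi LX$ would give $m\ge2m-c$, contradicting $m\ge\ell>c$. Hence $LX\in\mathcal F_{\ge k}$, which proves the claim.

**Parts (a) and (b).** Deleting the terms of degree at least $k$ from $P$ changes neither the coset $P\mathcal G_\ell$ nor membership in $\mathcal P_k$. So we may assume that $P$ is a polynomial. Replacing $M$ by $P^{-1}(M)$, which preserves real-analyticity, reduces us to $P=\mathrm{id}$.

Any map that normalizes $M$ lies in $\mathcal P_k$, by Proposition 1.1.4. This proves the last sentence of (a). If such a map lies in $\mathcal G_\ell$, then it lies in $\mathrm{id}+\mathcal X'$ by (7.1). Existence, uniqueness and convergence now follow from Proposition 5.4.

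**Part (c).** Let $\Gamma_k$ be the image of $\mathcal P_k$ in $\mathcal G/\mathcal G_\ell$. By §6 it is a semialgebraic subgroup, hence a Lie group with finitely many components. The sequence $\Gamma_k$ decreases. First its dimension and then its number of components become constant, so $\Gamma_k=\Gamma$ for all large $k$.

Let $\gamma\in\Gamma$, and choose representatives $P_k\in\mathcal P_k$. For $k'\ge k$, (7.1) gives
$$P_k^{-1}P_{k'}\in\mathcal P_k\cap\mathcal G_\ell\subset\mathcal G_{k-c}.$$
The $P_k$ therefore converge formally to a representative $P\in\bigcap_k\mathcal P_k$ of $\gamma$. This is a formal automorphism of $M_0$. It normalizes $M_0$, so it converges by (b). By (a), it is the only automorphism in its coset.

**The last assertions.** The proofs of (a)–(c) used holomorphic nondegeneracy only through the conclusion of Theorem 4.6. Let $L_1$ be the operator of a real-analytic member of $\mathcal C_{c+1}$. Its leading part is still $\theta$, so we may keep the same norms. On $\mathcal X_{\ge\ell}$ we have
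$$\pi L_1=I+\pi(L_1-L),$$
and the last term has loss $-1$ by Lemma 4.5. Hence $(\pi L_1)^{-1}\pi$ is a left inverse of $L_1$ with loss $c$, as required.

Finally, if $M_0$ is $r$-nondegenerate, then all $e_j$ vanish, and $c=(sr+1)\mu=(4(d+1)r+1)\mu$. ∎

## 8. Proof of Theorem 1.2.4

Use the polydiscs of §4. Since $L$ preserves degrees, Theorem 4.6 at one fixed small $t$ gives
$$|X|_T\le C|LX|_T\qquad\text{for }X\in\mathcal X_m,\ m\ge\ell,$$
with $C$ independent of $m$. In particular, $L$ is injective in these degrees.

Let $\mathcal X'$ and $\mathcal N$ be as in (1.2.3). On $\mathcal F_m$, define $\pi'$ as the orthogonal projection onto $L\mathcal X_m$ followed by the inverse of $L|_{\mathcal X'\cap\mathcal X_m}$. These maps are uniformly bounded, so $\pi'$ is tame with loss $0$. Its kernel is $\mathcal N$.

By §6, $P^{-1}(M)\in\mathcal C_1$. Apply Proposition 5.4 to this submanifold, with $a=k=1$ and $c'=0$. This gives existence, uniqueness and convergence of $X$.

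It remains to factor a normalizing map $K\in\mathcal G$. By (6.1), its part $K_0$ of degree zero is a polynomial automorphism of $M_0$, and $K_0^{-1}K\in\mathcal G_1$.

If $Y\in\mathcal X_m$ and $LY=0$, then the real part of the vector field $Y$ is tangent to $M_0$. Hence $\exp Y\in\operatorname{Aut}(M_0,0)\cap\mathcal G_m$. Composing an element of $\mathcal G_1$ on the left with $\exp(-Y)$ subtracts $Y$ from its component of degree $m$ and leaves the lower components unchanged. Doing this for $m=1,\dots,\ell-1$, we obtain
$$K=P\circ(\mathrm{id}+X),\qquad P\in\operatorname{Aut}(M_0,0)\cap\mathcal G,\quad X\in\mathcal X'.$$

Suppose there were a second factorization, with $\tilde X\ne X$. Then $(\mathrm{id}+\tilde X)\circ(\mathrm{id}+X)^{-1}$ would be an automorphism of $M_0$. Its first term after the identity is the lowest term of $\tilde X-X$. By (5.1) with $F=N=0$, this term lies in $\ker L$. It is also orthogonal to $\ker L$, a contradiction. ∎

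## 9. Proof of Theorem 1.3.2

Let $d=1$. Replace $\bar Z$ by an independent variable $\zeta=(\chi,\tau)$. Then $\rho_0=\omega\cdot(\Theta_0-\tau)$ for a convergent unit $\omega$, and the part of lowest weight in $\rho_0$ is the real polynomial $\rho_*=\omega(0)(\theta-\tau)$.

**The equation.** The members of $\mathcal C_k$ are exactly the hypersurfaces $\rho_0+F=0$ with $F\in\mathcal H_{\ge k}$. Such a hypersurface belongs to $\mathcal C_k$ by the implicit function theorem. Conversely, a real defining function of $M\in\mathcal C_k$ has the form
$$\omega'\cdot(\Theta-\tau)=(\omega'/\omega)\rho_0+\omega'\cdot(\Theta-\Theta_0).$$
The terms of lowest weight show that $(\omega'/\omega)(0)$ is real. Take real parts and divide by $\operatorname{Re}(\omega'/\omega)$. The resulting $F$ can be taken convergent if $M$ is real-analytic.

Let $\mathcal U_m$ be the space of real homogeneous polynomials of weight $m$ in $(Z,\bar Z)$, to which we assign degree $m$. A map $\mathrm{id}+X\in\mathcal G_1$ sends $\{\rho_0+N=0\}$ to $\{\rho_0+F=0\}$ if and only if, for some $U\in\mathcal U_{\ge1}$,

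$$\begin{aligned}
N&=(1+U)\cdot(\rho_0+F)\bigl(Z+X(Z),\zeta+\bar X(\zeta)\bigr)-\rho_0\\
&=F+\tilde L(X,U)+\tilde R(X,U),
\end{aligned}\tag{9.1}$$

where
$$\tilde L(X,U)=\rho_{0,Z}X(Z)+\rho_{0,\zeta}\bar X(\zeta)+U\rho_0.$$
The series $U$ is then unique, and its order is at least the minimum of the orders of $X$, $F$ and $N$.

**The norms.** For a polynomial $h(Z,\zeta)$, let $|h|_T$ be the $L^2$ norm of $h(Z,\chi,\theta(Z,\chi)+\eta)$ on the tori $T_j\times\{|\eta|=\varepsilon\}$. Give $\eta$ the weight of $w$. The proof of Lemma 4.2(d) still applies, so (4.3) again defines a Banach algebra of convergent series.

The norm of $X(Z)$ is unchanged, and $\|\bar X(\zeta)\|\le C\|X\|$ by Lemma 4.2(c). Thus $\tilde L$ is tame with loss $0$. The remainder $\tilde R$ satisfies (5.2) and Lemma 5.3, with $(X,U)$ in place of $X$. The proofs are the same, since (9.1) involves only products and substitution into the given series $\rho_0+F$. Proposition 5.4 therefore holds for (9.1).

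**The left inverse.** For $G\in\mathcal H_{\ge1}$, put $\gamma G=(G/\omega)|_{\tau=\Theta_0}$. Then

$$\gamma\tilde L(X,U)=LX.\tag{9.2}$$

If $h(Z,\chi,\theta+\eta)=\sum_\nu h^{(\nu)}(Z,\chi)\eta^\nu$, then $\|h^{(\nu)}\|\le\varepsilon^{-\nu}\|h\|$. Since $\|\Theta_0^t-\theta\|\le\varepsilon/2$ for small $t$, it follows that $\gamma$ is tame with loss $0$.

For $G\in\mathcal H_m$, define $\kappa_0G\in\mathcal U_m$ by requiring $\rho_*\kappa_0G$ to be the orthogonal projection of $G$ onto $\rho_*\mathcal U_m$. On our tori, $|\rho_*|$ has the constant value $|\omega(0)|\varepsilon$. Hence $\kappa_0$ is tame with loss $0$. The operator $U\mapsto\kappa_0(U\rho_0)$ is the identity plus an operator with loss $-1$. Composing its inverse with $\kappa_0$ gives an operator $\kappa$ with loss $0$ such that $\kappa(U\rho_0)=U$.

Given $G$, put $X=\pi\gamma G$, and let $U$ be the part of $\kappa(G-\tilde L(X,0))$ of degree at least $\ell$. By (9.2), the map $G\mapsto(X,U)$ is a left inverse of $\tilde L$ on $\mathcal X_{\ge\ell}\times\mathcal U_{\ge\ell}$. It is tame with loss $c$.

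**Conclusion.** In the general case, §7 now applies with $(X,U)$, $\tilde L$ and $\mathcal H$ in place of $X$, $L$ and $\mathcal F$. Here we use that $U\in\mathcal U_{\ge\ell}$ in (9.1) whenever $X\in\mathcal X_{\ge\ell}$ and $F,N\in\mathcal H_{\ge k}$.

In the homogeneous case, (9.2) shows that $\tilde L$ is injective on $(\mathcal X'\cap\mathcal X_m)\times\mathcal U_m$ and has the same image there as on $\mathcal X_m\times\mathcal U_m$. So §8 applies with $\mathcal X'\times\mathcal U_{\ge1}$ in place of $\mathcal X'$. The component of degree $m$ of $\mathcal N^{\mathbb R}$ is then the orthogonal complement of $\tilde L(\mathcal X_m\times\mathcal U_m)$ in $\mathcal H_m$.

In both cases Proposition 5.4 gives uniqueness of the whole solution $(X,U,N)$, and hence of $N$. ∎
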